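\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\DD{\mathbb D}\def\EE{\mathbb E}
\def\1{\mathbf 1}\def\eps{\varepsilon}\def\les{\lesssim}\def\ges{\gtrsim}
\def\sx{\mathsf x}\def\sy{\mathsf y}\def\sP{\mathsf P}\def\sC{\mathsf C}\def\sM{\mathsf M}
\def\sg{\mathsf g}\def\ff{\mathsf f}\def\tq{\tilde q}\def\tj{\tilde\jmath}
\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cP{\mathcal P}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cM{\mathcal M}
\def\plog{\mathrm{pl}}\def\Re{\operatorname{Re}}\def\curl{\operatorname{curl}}
\def\Av{\operatorname{Av}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{The second term in the Ajtai--Koml\'os--Tusn\'ady theorem}
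\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the second term in the expected length of the optimal matching between two samples of $n$ uniform points in the square or the flat two-torus. This length is a constant times $\sqrt{n(\log n-\gamma\log\log n+O(\log\log\log n))}$, where $\gamma\in(\frac{13}{36},\frac38)$ is given explicitly by the radial solution of a Monge--Amp\`ere equation. The same expansion holds for the matching to the Lebesgue measure. The iterated logarithm comes from the interaction between neighboring scales. We compute this interaction by means of a large-scale regularity estimate for the renormalized transport problems which is insensitive to their degenerating ellipticity.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the optimal matching problem in its original form. Let $\mu_n$ and $\mu_n'$ be the empirical measures of two independent samples of $n$ independent uniform points in the unit square, and consider
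\begin{equation}\label{problem}
\EE\, W_1(\mu_n,\mu_n')\qquad\text{and}\qquad \EE\, W_1(\mu_n,dx).
\end{equation}
Here $W_1$ is the Wasserstein distance for either the Euclidean or the periodic metric. Thus $nW_1(\mu_n,\mu_n')$ is the total length of the shortest matching between the samples.

Ajtai, Koml\'os and Tusn\'ady \cite{AKT} proved that these quantities are of order $\sqrt{\log n/n}$. The logarithm counts the scales between the interpoint distance and the size of the system. For a long time, finer results were limited to the quadratic cost. There, Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} predicted that $n\EE W_2^2(\mu_n,\mu_n')$ differs from $\frac{1}{2\pi}\log n$ by a convergent term. Ambrosio, Stra and Trevisan \cite{AST} proved the leading order. Goldman, Huesmann and Otto \cite{GHO} developed a large-scale regularity theory that describes the optimal map at every scale, and later bounded the remainder in the cost by $O(\log\log n)$ on the torus \cite{GHO2}.

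For other costs the scales interact already at leading order. The existence of the limit in \eqref{problem}, a problem posed in \cite[Research Problem 4.5.4]{Tal}, was obtained only recently. Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT} proved it on the torus for all finite exponents, and found that the interaction of scales is governed by a parabolic Monge--Amp\`ere flow. Huang, Wang, Wu and Meng \cite{HWWM} treated $W_1(\mu_n,dx)$ on the square. Both results are of first order, without a rate. For the min-max cost we refer to \cite{OP,COPW}.

Our aim is the next term in \eqref{problem}. Let $u=u(r)$ be the positive, concave, radial solution of
\begin{equation}\label{MA}
\det D^2u=u^{-2}\quad\text{in the unit disk }\DD,\qquad u=0\quad\text{on }\partial\DD
\end{equation}
(see Lemma \ref{lem:u}), and put
\begin{equation}\label{gamma}
\gamma:=\frac12-\frac{2u(0)-\int_0^1 u\,(u')^2\,\frac{dr}{r}}{4\int_0^1\frac{r}{u}\,dr}.
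\end{equation}

\begin{theorem}\label{thm:main}
We have $\frac{13}{36}<\gamma<\frac38$. Both on the square and on the torus, as $n\to\infty$,
\begin{align*}
\EE\, W_1(\mu_n,\mu_n')&=u(0)\sqrt{\frac{\log n-\gamma\log\log n+O(\log\log\log n)}{2\pi n}},\\
\EE\, W_1(\mu_n,dx)&=u(0)\sqrt{\frac{\log n-\gamma\log\log n+O(\log\log\log n)}{4\pi n}}.
\end{align*}
\end{theorem}

In particular, the normalized cost approaches its limit from below, at the exact rate $\log\log n/\log n$. The bounded correction to $\log n$ predicted for the quadratic cost therefore has no analogue for the length. The proof does not rely on \cite{AGGT,HWWM}; comparing the statements shows that $u(0)$ is the constant $\kappa_1\approx0.852$ of \cite{AGGT}. A numerical evaluation, which we do not use, gives $\gamma\approx0.366$. We do not know whether the remainder $O(\log\log\log n)$ is bounded.

\subsection{Main ideas for the proof of Theorem \ref{thm:main}}

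We rescale to unit density, so that the system has size $L=\sqrt n=e^T$. The cost is the supremum of $\fint\phi\,\zeta$ over $|\nabla\phi|\le1$, where $\zeta$ is the normalized fluctuation of the point process. The effect of the scales below $e^t$ is to add a term $\fint U_t(\nabla\phi)$ to this functional. To leading order $U_t$ solves $\partial_tU=\frac12(\det D^2U)^{-1/2}$, the Legendre transform of the flow of \cite{AGGT}, so that $U_t\approx\sqrt t\,u$. We compute the next term of the flow. Writing $U=u\sqrt\tau$, it becomes approximately
\[
\partial_t\tau=1+\tfrac1t(\cL\tau-b),
\]
with an explicit function $b$ and a diffusion operator $\cL$ on $\DD$. This operator has an invariant \emph{probability} measure $\varpi\propto u^{-1}dp$. The forcing is therefore resonant, and $\tau\approx t-(\int b\,d\varpi)\log t$. This is the origin of $\gamma=2\int b\,d\varpi$.

\subsubsection{The Gaussian part}

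On large scales we replace $\zeta$ by white noise and switch on its Fourier modes continuously. This is in the spirit of Polchinski's equation \cite{Pol} and of the scale-by-scale arguments in \cite{CMOW,ABK,AGGT}. The derivative of the expected cost is then given exactly by the inverse of the equation linearized at the optimal slope $q=\nabla\phi$. To expand it to second order, we need a precise description of $q$.

The difficulty is that $q$ comes close to $\partial\DD$, where the ellipticity degenerates, and that $\varpi$ has heavy tails there. As in \cite{GHO}, one has to work in affine frames adapted to the solution, but here their distortion is unbounded. We write $q=\tq+Y(x,\tq)$, where $Y(\cdot,p)$ is the nonlinear corrector for the highest frequencies. In the usual two-scale expansion (see e.g.\ \cite{FN}) such a formula is an approximation; here it defines $\tq$. The map $\tq$ turns out to be quasiregular up to a tiny error. Since a map from the torus to the plane has degree zero, its gradient must be tiny (Proposition \ref{prop:slow}). This is a variant of a classical argument for planar equations \cite[Chapter 12]{GT}, and it replaces the Campanato iteration of \cite{GHO}.

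\subsubsection{The Poisson part}

The Gaussian analysis reaches down to $t=(\log T)^K$. The remaining scales form a smaller copy of the whole problem. The two parts are easily glued if the noise has a spectral gap of $O(\log t)$ scales between them. For the lower bound we create the gap by deleting noise. For the upper bound we write the noise as the average of two noises with gaps at different places. A bootstrap shows that the smaller copy is known up to an error $O(\log t)$ in $\tau$, and this is the remainder in Theorem \ref{thm:main}.

\subsection{Outline}

Section \ref{sec:prelim} contains the analysis of \eqref{MA}, sub- and supersolutions of the corrected flow, and two lemmas on the Poisson process. In Section \ref{sec:main} we prove the comparison result for Gaussian noise, Theorem \ref{thm:flow}. Section \ref{sec:appl} contains the gluing constructions and the proof of Theorem \ref{thm:main}.

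\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $A\les B$ if $A\le CB$ with $C$ depending only on the fixed parameters of the proof, and $A\sim B$ if $A\les B\les A$. On $\T_L=(\R/L\Z)^2$ we let $e_k(x)=e^{ik\cdot x}$ and $\hat f(k)=\fint f\bar e_k$ for $k\in\frac{2\pi}L\Z^2$. For a function $m$ of $k$, we denote by $mf$ the result of applying the Fourier multiplier $m$ to $f$. We set $\av F:=\EE\fint F$. For a measure $f$ of mean zero,
\[
X[f]:=\nabla(-\Delta)^{-1}f,\qquad \|f\|_*:=\fint|X[f]|.
\]
We shall use the standard inequality
\begin{equation}\label{bern}
\fint|\Psi|\les N^{-1}\fint|\nabla\Psi|\qquad\text{if }\hat\Psi(k)=0\text{ for }|k|\le N.
\end{equation}
A stationary field $F$ has spectral density at most $S$ if $\EE|\hat F(k)|^2\le SL^{-2}$ for all $k$. A \emph{Gaussian noise of density $\kappa$} is a real, centered, stationary Gaussian field $\xi$ with $\hat\xi(0)=0$ and $\EE|\hat\xi(k)|^2=2\pi\kappa(k)L^{-2}$ for $k\ne0$. We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[e,\infty)$.

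\subsection{The Monge--Amp\`ere profile}

For $p\in\DD$ let $r=|p|$ and $\delta=1-r$. For a smooth radial $U$ with $a:=-D^2U>0$, the eigenvalues of $a$ are $a_1=-U''$ and $a_2=-U'/r$. We define
\[
c_1=\frac{(\log a_1a_2)'}{4\sqrt{a_1}},\qquad c_3=\frac{(\log a_1a_2^{-3})'}{4\sqrt{a_1}},\qquad \lambda=\frac{\sqrt{a_1}-\sqrt{a_2}}{\sqrt{a_1}+\sqrt{a_2}},
\]
\begin{equation}\label{defR}
I[U]=-\frac{c_1^2}2+c_1c_3\Big(\frac\lambda2+\frac{\lambda^2}4\Big),\qquad
\cR[U]=\frac1{2\sqrt{\det a}}+\frac{I[U]}{2\det a}.
\end{equation}
In the radial--tangential frame, normalized with respect to $a$, the tensor $-D^3U$ has components
\begin{equation}\label{cubic}
\sC_{111}=3c_1+c_3,\qquad \sC_{122}=c_1-c_3,\qquad \sC_{112}=\sC_{222}=0.
\end{equation}
The corrected flow will be $\partial_tU=\cR[U]$. In the rest of this subsection $U=u$.

\begin{lemma}\label{lem:u}
Equation \eqref{MA} has a radial solution, smooth and positive in $\DD$, with
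\[
u\sim\delta^{3/4},\qquad a_1\sim\delta^{-5/4},\qquad a_2\sim\delta^{-1/4},\qquad |u^{(j)}|\les_j\delta^{3/4-j},\qquad a_1\ge a_2\ge 1/u(0).
\]
The functions $\sx=a_1/a_2-1$ and $\sy=-ru'/u$ satisfy $2\sx<\sy<3\sx$ on $(0,1)$, and $\delta\sx\to\frac14$, $\delta\sy\to\frac34$ as $r\to1$.
\end{lemma}

\begin{proof}
The equation reads $u'u''=r/u^2$. In the variable $z=r^2$ it becomes $u_z=-\frac12(\int_0^1u(\theta z)^{-2}d\theta)^{1/2}$. By contraction it has a unique local solution with $u(0)=1$, which is analytic in $z$. The solution continues as long as it is positive. Being concave and decreasing, it vanishes at some $R<\infty$, and we replace it by $u(R\,\cdot)/R$. From $d|u'|^3/du=-3r/u^2$ we get $u|u'|^3\to3$ at the boundary. This gives the asymptotics of $u,u',u''$, and the higher derivatives are bounded by differentiating the equation.

With a dot denoting $r\,d/dr$, we have $\dot a_2=\sx a_2$ and $\dot a_1=(2\sy-\sx)a_1$. Hence
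\begin{equation}\label{sys}
\dot\sx=2(1+\sx)(\sy-\sx),\qquad \dot\sy=\sy(2+\sx+\sy),
\end{equation}
and therefore
\[
(\sy-2\sx)^{\textstyle\cdot}=(\sy-2\sx)(\sy-\sx-2)+2\sx^2,\qquad
(3\sx-\sy)^{\textstyle\cdot}=(3\sx-\sy)(\sy-2\sx-4)+6\sx.
\]
Since $\sy>0$ and $\sx,\sy\to0$ as $\log r\to-\infty$, variation of constants gives successively $\sx>0$, $\sy>2\sx$ and $\sy<3\sx$. In particular $a_2$ increases from $a_2(0)=1/u(0)$.
\end{proof}

We measure vectors $z$ at $p$, and accordingly tensors, in the norm
\[
|z|_p^2:=\frac{-D^2u(p)z\cdot z}{u(p)}\sim\frac{z_{\rm rad}^2}{\delta^2}+\frac{z_{\rm tan}^2}{\delta}.
\]
Near $\partial\DD$ we have $|D^j\delta|_p\les_j\delta$, so that $|D^jf|_p\les_j\sum_{1\le i\le j}\delta^i|f^{(i)}|$ for radial $f$. Let
\[
\cL f:=\frac u4\,\nabla\cdot\big((-D^2u)^{-1}\nabla f\big)=\frac14(-D^2u)^{-1}:(uD^2f+2\nabla u\otimes\nabla f).
\]
The two expressions agree by \eqref{MA}, since the cofactor matrix is divergence-free. For radial $f$,
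\begin{equation}\label{Lrad}
\cL f=\frac u{4r}\Big(\frac{rf'}{a_1}\Big)'=\frac{\ddot f-(2\sy-\sx)\dot f}{4\sy(1+\sx)}.
\end{equation}
Let $\varpi$ be the probability measure proportional to $u^{-1}dp$. By \eqref{Lrad}, $\int\cL f\,d\varpi=0$ if $\cL f$ is bounded and $|f'|\les1/\delta$. In particular,
\begin{equation}\label{lyap}
\cL\log\frac1u=\frac12-\frac{\sy}{4(1+\sx)}\ \xrightarrow[r\to1]{}\ -\frac14,\qquad \int\frac{\sy}{1+\sx}\,d\varpi=2.
\end{equation}

\begin{lemma}\label{lem:gamma}
The function $b:=-uI[u]$ satisfies $\int b\,d\varpi=\gamma/2$, and $\frac{13}{36}<\gamma<\frac38$. There is a smooth radial $h$ with $\cL h=b-\gamma/2$, $|h|\les1+|\log u|$, and $|D^jh|_p\les_j1$ for $j\ge1$.
\end{lemma}

\begin{proof}
We have $(c_1,c_3)=(\sy,\sy-2\sx)/(2r\sqrt{a_1})$ and $r^2a_1=u\,\sy(1+\sx)$, so that
\[
b=\frac{2\sy-(\sy-2\sx)(2\lambda+\lambda^2)}{16(1+\sx)}.
\]
Let $A=\sqrt{1+\sx}$ and $f=\log(A^{1/2}+A^{-1/2})$. Then $\dot f=\frac\lambda2(\sy-\sx)$, $\dot\lambda=\frac{1-\lambda^2}2(\sy-\sx)$ and $\sx(1-\lambda)^2=4\lambda$. By \eqref{sys} and \eqref{Lrad},
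\[
4\sy(1+\sx)\cL f=\frac{1-\lambda^2}4(\sy-\sx)^2+\frac\lambda2(\sx^2+2\sx+2\sx\sy-\sy^2),
\]
which gives
\[
b-\cL f=\frac{3\sy^2-(\sy-2\sx)^2}{32\,\sy(1+\sx)}=\frac{\sy}{16(1+\sx)}+\frac{\sx(\sy-\sx)}{8\,\sy(1+\sx)}.
\]
The first expression, together with $0<\sy-2\sx<\sy/3$ and \eqref{lyap}, shows that $\frac{13}{36}<2\int b\,d\varpi<\frac38$. For the second we use $A=ua_1=r/(u|u'|)$ and $\dot A=(\sy-\sx)A$:
\[
\int_0^1\frac{\sx(\sy-\sx)}{\sy(1+\sx)}\frac ru\,dr=\int_0^1u\,(A+A^{-1})'\,dr=-2u(0)+\int_0^1\frac ru\,dr+\int_0^1u(u')^2\frac{dr}r.
\]
Hence $2\int b\,d\varpi=\gamma$. Finally, define $h$ by $h(0)=0$ and
\[
\frac{rh'}{4a_1}=\int_0^r\Big(b-\frac\gamma2\Big)\frac{r'}{u}\,dr'=-\int_r^1\Big(b-\frac\gamma2\Big)\frac{r'}u\,dr'.
\]
Since $|b^{(j)}|\les_j\delta^{-j}$, we get $|h^{(j)}|\les_j\delta^{-j}$ for $j\ge1$.
\end{proof}

\subsection{Sub- and supersolutions}

For parameters $\beta,\eta\in(0,1]$ and $s,M\ge1$, let
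\[
\Lambda=Mu^{-\beta},\qquad F=\frac{\Lambda^{1+\eta}}{(s+\Lambda)^{\eta}},\qquad \tau=s+h+F,\qquad U^+_{s,M}=u\sqrt\tau .
\]
Let $U^-_s$ be given by the same formulas with $M$ and $\eta$ replaced by $1$.

\begin{lemma}\label{lem:barrier}
There are $0<\eta<\beta<\frac1{10}$ such that, for $s$ large and $1\le M\le s^{\eta/4}$, both $U=U^+_{s,M}$ and $U=U^-_s$ satisfy
\begin{equation}\label{reg}
\tau\sim s+\Lambda,\qquad -D^2Uz\cdot z\sim U|z|_p^2,\qquad |D^jU|_p\les_jU,\qquad |U-\sqrt s\,u|\les s^{-1/2},
\end{equation}
and
\begin{align}
\Big(1-\frac\gamma{2s}+s^{-1-\eta/3}\Big)\partial_sU^+&\ge\cR[U^+]+u\tau^{-7/4},\label{super}\\
\Big(1-\frac\gamma{2s}-s^{-1-\eta/3}\Big)\partial_sU^-&\le\cR[U^-]-u\tau^{-7/4}.\label{sub}
\end{align}
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\beta$ and $\eta$, provided $s$ is large in terms of them. The first and last claims in \eqref{reg} follow from the bound on $h$ and from $uF\les1$. Let $\theta=F/(s+\Lambda)\le1$. As a function of $\log\Lambda$, $F$ satisfies $F\le F'\le2F$ and $|F^{(j)}|\les_jF$. Hence
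\[
|D^j\log\tau|_p\les_j\sigma:=\beta\theta+\tau^{-1}\qquad(j\ge1),
\]
which gives the rest of \eqref{reg} for small $\beta$. Expanding the derivatives of $U=ue^{\frac12\log\tau}$, we find
\[
\frac{1}{\sqrt{\det a}}=\frac u{\sqrt\tau}\Big(1+\frac{\cL\tau}\tau+O(\sigma^2)\Big),\qquad \frac{I[U]}{\sqrt{\det a}}=\frac{-b+O(\sigma)}\tau.
\]
Moreover $\cL\tau=b-\frac\gamma2+\beta F'\cL\log\frac1u+O(\beta^2F)$ and $|\frac1\tau-\frac1s|\les\frac\theta s+s^{-3/2}$. Therefore
\[
\frac{2\sqrt\tau}u\big(\cR[U]\pm u\tau^{-7/4}\big)=1-\frac\gamma{2s}+\beta\frac{F'}\tau\cL\log\frac1u+O\big((\beta^2+s^{-1})\theta+s^{-5/4}\big),
\]
where $F'/\tau\sim\theta$. On the other hand, $\frac{2\sqrt\tau}u\partial_sU$ equals $1-\eta\theta$ for $U^+$ and $1-\theta$ for $U^-$. This proves \eqref{sub} for small $\beta$.

Where $\cL\log\frac1u\le-\frac18$, it also proves \eqref{super}, if first $\beta$ and then $\eta/\beta$ are chosen small. By \eqref{lyap}, the remaining region is compactly contained in $\DD$. There $\theta\les(M/s)^{1+\eta}\le s^{-1-\eta/2}$, and \eqref{super} holds as well.
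\end{proof}

We fix these $\beta$ and $\eta$. To $U$ we associate the convex, $1$-Lipschitz function $V(v)=\max_{|p|\le1}(p\cdot v+U(p))$. The maximum is attained where $v=-\nabla U(p)$, and there
\[
D^2V=a^{-1},\qquad \partial_sV=\partial_sU,\qquad V(v)-|v|=\int_r^1(1-r')|U''|\,dr'\sim U(p).
\]
By \eqref{reg} and the inequality $u(p)\le u(0)-|p|^2/(2u(0))$,
\begin{equation}\label{Vquad}
V(v)\le u(0)\sqrt s+\frac{u(0)|v|^2+C}{2\sqrt s}.
\end{equation}
We write $V_s$ for the function associated with $U^+_{s,1}$. With $\rho:=|v|+\sqrt s\sim\sqrt\tau\,\delta^{-1/4}$, we have
\begin{equation}\label{Vs}
V_s(v)-|v|\sim\rho\delta\sim\tau^2\rho^{-3},\qquad \partial_sV_s(v)\sim\tau\rho^{-3},\qquad \tau\ges s+\rho^\beta .
\end{equation}

\subsection{Localized transport problems}\label{sec:loc}

For a measure $f$ of mean zero on $\T_L$, a divergence-free field $v$ (usually a constant), $p\in\DD$ and $\ell>0$, let
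\begin{align*}
\cP(f;v,\ell)&:=\inf_{\Psi\in W^{1,1}(\T_L)}\fint|v+X[f]+\nabla^\perp\Psi|+\frac{|\Psi|}\ell,\\
\cD(f;p,\ell)&:=\max\Big\{\fint\psi f\ :\ |p+\nabla\psi|\le1,\ |\psi|\le\ell\Big\}.
\end{align*}
Both are convex in $f$ and $2$-Lipschitz for $\|\cdot\|_*$. Suppose that $f$ has an independent Gaussian noise as a summand. By Jensen's inequality, the expectations of $\cP$ and $\cD$ then increase with the density of this noise.

If $f$ is stationary, we may assume that finitely many almost optimal $\Psi$ (for constant $v$) and optimal $\psi$ are jointly stationary with $f$. It suffices to translate all of them, and $f$, by one independent uniform vector.

\subsection{The Poisson process}

Let $\mu,\tilde\mu$ be independent Poisson processes of intensity one on $\T_L$. Throughout, $\zeta$ denotes either $\sqrt{2\pi}\,\mu$ or $\sqrt\pi\,(\mu-\tilde\mu)$, with the spatial mean subtracted. In both cases $\EE|\hat\zeta(k)|^2=2\pi L^{-2}$ for $k\neq0$.

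A \emph{multiplier of level $T$} is a radial function $0\le m\le2$ with $m=0$ for $|k|\le e^{-T}$ and $m=1$ for $|k|\ge1$. If $\varphi_\eps$ is the Gaussian kernel of width $\eps$, then $X[f-\varphi_\eps*f]=\Gamma_\eps*f$ with $\|\Gamma_\eps\|_{L^1}\les\eps$ and $\Gamma_1\in L^{3/2}$. We estimate $\Gamma_1*\zeta$ by the von Bahr--Esseen inequality and the rest of $X[m\zeta]$ in $L^2$, and obtain
\begin{equation}\label{X32}
\av{|X[m\zeta]|^{3/2}}\les T^{3/4}.
\end{equation}

\begin{lemma}\label{lem:couple}
Let $1\le t\le\min(T,\log L)$. One can couple $\zeta$ with an independent pair $(\xi,\zeta')$, where $\xi$ is a Gaussian noise of density $\1_{|k|\le e^{-t}}$ and $\zeta'$ has the law of $\zeta$, so that for all multipliers $m$ of level $T$,
\[
\EE\big\|m\zeta-m\xi-m\1_{|k|>e^{-t}}\zeta'\big\|_*\les e^{-t/4}\sqrt T.
\]
\end{lemma}

\begin{proof}
It is enough to treat one Poisson process. Tile $\T_L$ by squares $Q$ of side $d\sim e^{t/2}$, and let $\Pi$ be the averaging operator on these squares. Let $\mathsf w,\mathsf w'$ be white noises whose modes coincide for $|k|>e^{-t}$ and are independent otherwise. The $W_2$ distance between a Poisson law and the Gaussian law of equal mean and variance is uniformly bounded \cite{Rio}. Thus quantile coupling gives Poisson variables $N_Q$, functions of $\mathsf w(Q)$, with $\EE|N_Q-d^2-\mathsf w(Q)|^2\les1$. Define $N'_Q$ from $\mathsf w'$ in the same way. In each $Q$ take one independent sequence of uniform points, and let $\mu$ and $\mu'$ consist of its first $N_Q$ and $N_Q'$ terms. Then $\mu'$ is independent of the low modes of $\mathsf w$, which define $\xi$.

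The following Fourier coefficients have second moment $\les e^{-t/2}L^{-2}$:
\begin{itemize}
\item all those of $\Pi(\mu-1-\mathsf w)$ and $\Pi(\mu'-1-\mathsf w')$;
\item all those of $(1-\Pi)(\mu-\mu')$, because $\EE|N_Q-N_Q'|\les d$;
\item all those of $(1-\Pi)(\mathsf w-\mathsf w')$, and those of $(1-\Pi)\mu$ and $(1-\Pi)\mathsf w$ with $|k|\le e^{-t}$, because $(1-\Pi)\1_{|k|\le e^{-t}}$ has norm $\les de^{-t}$ on $L^2$.
\end{itemize}
Hence the same holds for all coefficients of the difference $f$ in the statement. Also $\av{|f|}\les1$. With $\eps=e^{-t/4}$ we conclude from $\|f\|_*\les\eps\fint|f|+(\fint|X[\varphi_\eps*f]|^2)^{1/2}$.
\end{proof}

The next lemma says that a strong background flux absorbs the noise at very small cost.

\begin{lemma}\label{lem:crude}
Let $t$ be large, let $m$ be a multiplier of level $t$, and let $v\in\R^2$ satisfy $|v|^\beta\ge t^2$ and $e^t|v|^2\le L$. There is $\Psi$, jointly stationary with $\zeta$, such that $\EE|\Psi|\les e^t|v|$ and
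\[
\EE|v+X[m\zeta]+\nabla^\perp\Psi|-|v|\les|v|^{-3+3\beta/2}+|v|e^{-t}.
\]
\end{lemma}

\begin{proof}
We use orthonormal coordinates in which $v=(\rho,0)$. Let $A=\rho^{2-\beta}$ and $R=\operatorname{diag}(A^{1/2},A^{-1/2})$. The function $\mathsf n(z)=|z|-z_1$ is convex and $1$-homogeneous, hence subadditive. Let $\varphi_\pm$ be smooth probability densities, even in $x_2$ and supported in the disks of radius $\frac12$ around $(\mp1,0)$.

Connect each atom of sign $\pm$, located at $z$, to the density $\varphi_\pm(R^{-1}(\cdot-z))$ by segments. This produces a flux $J_0$ such that $-\nabla\cdot J_0$ is the signed sum of the atoms minus that of the densities. For both signs the flux runs along vectors $Rw$ with $|w-(1,0)|\le\frac12$. Therefore $\EE\,\mathsf n(J_0)\les A^{-3/2}$ and $\EE J_0=(O(\sqrt A),0)$.

Each Poisson process enters $f:=m\zeta+\nabla\cdot J_0$ through the multiplier $\hat\varphi_\pm(Rk)-1+m(k)$. Define $Z$ by $\hat Z=iRk|Rk|^{-2}\hat f$, so that $-\nabla\cdot RZ=f$. Since $L\ge e^tA$, we may compare sums with integrals. The symbol $\sigma$ that produces $Z$ then satisfies $L^{-2}\sum|\sigma|^2\les t+\log A\les\rho^{\beta/2}$ and $L^{-2}\sum|\sigma|\les1$. By Rosenthal's inequality, $Z$ has norm $\les_\alpha\rho^{\beta/4}$ in $L^\alpha$ for every $\alpha<\infty$. For $J=J_0-\EE J_0+RZ$ we obtain
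\begin{align*}
\EE|v+J|-\rho&=\EE\,\mathsf n(v+J)\le\EE\,\mathsf n(J_0)+\EE\,\mathsf n(v-\EE J_0+RZ)\\
&\les A^{-3/2}+\frac{\EE|Z|^2}{A\rho}+\sqrt A\,\EE\big[|Z|\1_{|Z|>\rho^{\beta/2}/4}\big]\les\rho^{-3+3\beta/2}.
\end{align*}
For $|k|\le e^{-t}$ the spectral density of $J$ is $\les A$. So $\chi(e^{t+1}|k|)J$ has $L^2$ norm $\les\rho e^{-t}$, and it is divergence-free. What remains of $J$ has the form $X[m\zeta]+\nabla^\perp\Psi$, and \eqref{bern} bounds $\Psi$.
\end{proof}

\section{The main estimate}\label{sec:main}

In this section $T$ is a large parameter and $B\ge100$ is fixed. We write $T^C$ for powers whose exponent depends only on $B$, and $\plog$ for powers of $\log T$ with an absolute exponent. Two more constants $B_1\ll B_2$ will appear. A quantity is \emph{negligible} if it is $O(T^{-N})$, where $N$ can be made as large as we wish by choosing $B_1$ and then $B_2$ large.

Let $0\le\kappa\le4$ be a radial function which, as a function of $\log|k|$, has a bounded number of jumps and is uniformly Lipschitz between them. Let $\xi_t$ be a Gaussian noise of density $\kappa_t(k)=\kappa(k)\chi(e^t|k|)$. For $V$ associated with $U^+_{s,M}$ or $U^-_s$, we set
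\begin{equation}\label{Phi}
\Phi^\pm(s,t):=\EE\inf\Big\{\fint V(j)-p_0\cdot j\ :\ j\in v+X[\xi_t]+\cK\Big\}
\end{equation}
in either of the following situations.
\begin{itemize}
\item[(P)] $p_0=0$, and $\cK$ consists of the divergence-free $L^2$ fields with frequencies $|k|>N_0$. The field $v\in L^2$ is divergence-free. It is either constant or a linear function of the modes $|k|\le N_0$ of the noise.
\item[(D)] $p_0\in\DD$, $v=0$, $N_0=0$, and $\cK$ consists of all divergence-free $L^2$ fields.
\end{itemize}
In case (D), by Fenchel duality, the infimum equals
\begin{equation}\label{dual}
\max\Big\{\fint\phi\,\xi_t+U(p_0+\nabla\phi)\ :\ |p_0+\nabla\phi|\le1\Big\}.
\end{equation}

\begin{theorem}\label{thm:flow}
There is an absolute constant $K$ such that the following holds for large $B_2$, any fixed $C'$, and large $T$. Let $t_1\le t_0\le t_1+2T$ and $\max(N_0,L^{-1})\le e^{-t_0}T^{-B_2}$. Assume that $|\kappa(e^{-t})-1|\le T^{-B}$ for $t_1+C'\log T\le t\le t_0-C'\log T$. Let $\log^KT\le s_1\le T$ and $M\le s_1^{\eta/4}$. Then there are $s_0^\pm\ge s_1$ with
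\begin{equation}\label{clock}
s_0^\pm=s_1+\int_{t_1}^{t_0}\kappa(e^{-t})\,dt-\frac\gamma2\log\frac{s_0^\pm}{s_1}+O(1)
\end{equation}
such that
\[
\Phi^+(s_1,t_1)\le\Phi^+(s_0^+,t_0)+T^{-B/5},\qquad \Phi^-(s_1,t_1)\ge\Phi^-(s_0^-,t_0)-T^{-B/5}.
\]
\end{theorem}

For the proof we add $\frac\eps2|j|^2$ to $V$, with $\eps$ arbitrarily small depending on all other data, and let $\eps\to0$ at the end. Let $W$ be the Legendre transform of the regularized function, and from now on let $a=D^2W$. Put
\[
\Omega_i=\{p\in\DD:\delta>2^{-i}T^{-B}\}.
\]
Let $\chi_i$ be cut-off functions which equal $1$ on $\Omega_i$, are supported in $\Omega_{i+1}$, and satisfy $|D^j\chi_i|_p\les_j1$. As $\eps\to0$, $W$ converges to $-U$ in $C^\infty(\Omega_5)$, and we do not distinguish them there. In particular,
\begin{equation}\label{abounds}
a\ge1\ \text{ on }\R^2,\qquad a\le T^C\ \text{ on }\Omega_5,\qquad a^{-1}\les T^{-B/4}\ \text{ outside }\Omega_{-1}.
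\end{equation}
By elliptic regularity the regularized problem has a smooth minimizer $j$. We write $j=\nabla W(q)$. Then
\begin{equation}\label{EL}
a(q):Dq=-\xi_t,\qquad \curl q\text{ has only frequencies }|k|\le N_0.
\end{equation}
Since $|q|\le1+\eps|j|$, we also have $\av{|q|^2}\les1$.

In Sections \ref{sec:slow} and \ref{sec:second} we fix $t\in[t_1,t_0]$ and $s\in[s_1,T^2]$, and we rescale space by $e^{-t}$. This preserves the normalization of the noise. The noise $\xi=\xi_t$ then has frequencies $|k|\le e$, and $N_0,L^{-1}\le T^{-B_2}$. We take $K$ so large that every factor $\plog$ below is much smaller than $s^{1/4}$.

\subsection{Large-scale regularity}\label{sec:slow}

Write $\xi=\xi'+\xi''$, where $\xi'$ contains the modes $|k|>T^{-B_1}$. For $p\in\Omega_4$ and the constant matrix $a=a(p)$, let
\[
X_p=\nabla(-\nabla\cdot a\nabla)^{-1}\xi',\qquad \sP=\nabla(\nabla\cdot a\nabla)^{-1}\nabla\cdot a.
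\]
After a linear change of variables, $\sP$ is a matrix of second-order Riesz transforms on a flat torus. Hence its norm on $L^\alpha$, with vectors measured by $|\cdot|_p$, is $\les\alpha$ for $\alpha\ge2$ (by transference \cite[Theorem VII.3.8]{SW}).

Let $F(x,p)$ be stationary in $x$, and let $\omega(p)$ be a weight with $|D\log\omega|_p\les1$. We write $F=\cO(\omega)$ if
\[
\av{|\partial_x^iD_p^jF(\cdot,p)|_p^\alpha}^{1/\alpha}\les\plog\,\omega(p)\qquad\text{for } i\le2,\ j\le3,\ \alpha\les\log T,\ p\in\Omega_4 .
\]
The set $\Omega_3$ is covered by $T^C$ balls of small fixed radius for the norms $|\cdot|_p$. We apply Sobolev's inequality on each of them with $\alpha=\log T$. This shows that $\sup_{p\in\Omega_3}|\partial_x^iD_p^jF|_p/\omega$ has $L^\alpha$ norm at most $\plog$ for $i,j\le2$. By Markov's inequality, with one more factor $\log T$, the supremum is at most $\plog$ outside a \emph{bad set}. By this we mean a random set $\mathcal B\subset\T_L$ with $\av{\1_{\mathcal B}}\les_NT^{-N}$ for all $N$.

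\begin{lemma}\label{lem:cell}
There is a smooth stationary field $Y(x,p)$, a gradient in $x$, such that
\[
X_p,\,Y=\cO(\tau^{-1/2}),\qquad Y-X_p=\cO(\tau^{-1}),
\]
and $a(p+Y):\partial_xY=-\xi'$ wherever $|Y|_p<\log^{-2}T$.
\end{lemma}

\begin{proof}
We have $\EE\, aX_p\cdot X_p\les(\det a)^{-1/2}\log T$ and $U\sqrt{\det a}\sim\tau$. By \eqref{reg} this gives $\EE|X_p|_p^2\les\tau^{-1}\log T$. Derivatives in $x$ and $p$ multiply the symbol by bounded factors. Since $X_p$ is Gaussian, $X_p=\cO(\tau^{-1/2})$. Let
\[
\mathcal N_p(z)=\chi(|z|_p\log^2T)\,a(p)^{-1}\big(\nabla W(p+z)-\nabla W(p)-a(p)z\big).
\]
By \eqref{reg}, its Lipschitz constant is $\les\log^{-2}T$. So the equation $Y=X_p-\sP\mathcal N_p(Y)$ is solved by contraction in $L^\alpha$ for $2\le\alpha\les\log T$. Applying $\nabla\cdot a(p)$ gives the differential equation, and smoothness follows from elliptic regularity.

Next, $|D_p^j\mathcal N_p|_p\les|z|_p^2$ and $|D_p^jD_z\mathcal N_p|_p\les|z|_p$, while the higher derivatives that occur are at most $\plog$. Moreover $D_p\sP=\sP a^{-1}(D_pa)(1-\sP)$. When we differentiate the fixed point equation, the highest derivative of $Y$ is absorbed by the contraction. Every other term coming from $\sP\mathcal N_p(Y)$ is at least quadratic in $Y$ and its lower derivatives. Both estimates follow by induction and H\"older's inequality.
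\end{proof}

\begin{proposition}\label{prop:slow}
There is a random Lipschitz map $\tq:\T_L\to\R^2$ with the following properties.
\begin{itemize}
\item[(i)] If $\tq\in\Omega_3$ then $|q-\tq|_{\tq}\le\plog\,\tau^{-1/2}$. Otherwise $q=\tq$.
\item[(ii)] Outside a bad set, $q=\tq+Y(x,\tq)$ wherever $\tq\in\Omega_2$.
\item[(iii)] $\av{\1_{\Omega_1}(\tq)\big(|D\tq|^2+(|Dq|-1)_+^2\big)}\le T^{-B_1}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $S(x)=\plog^{-1}\sup_{p\in\Omega_3}\sqrt\tau\,(|Y|_p+|D_pY|_p+|\partial_xY|_p)$, with $\plog$ chosen so that $\mathcal B=\{S\ge1\}$ is a bad set. Put
\[
\vartheta=\min(1,(2-S)_+),\qquad Z(x,p)=\vartheta(x)\chi_2(p)Y(x,p).
\]
Then $|D_pZ|_p\le\plog\,\tau^{-1/2}\ll1$ everywhere. Thus $p\mapsto p+Z(x,p)$ is a local diffeomorphism of $\R^2$ which is the identity outside $\Omega_3$, and so it is a diffeomorphism. Define $\tq$ by $q=\tq+Z(x,\tq)$. This gives (i) and (ii).

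Consider the matrix field
\[
\sM:=Dq-(\partial_xZ)(x,\tq)=(1+D_pZ)D\tq,\qquad \mathsf r:=|a(q):\sM|+|\sM_{12}-\sM_{21}|.
\]
On $\{\tq\in\Omega_2\}\setminus\mathcal B$, the equation in Lemma \ref{lem:cell} and \eqref{EL} have the same coefficient $a(q)$. Hence $\mathsf r=|\xi''|+|\curl q|$ there. On $\{\tq\in\Omega_2\}\cap\mathcal B$, the additional terms are bounded by $T^C$ in fourth mean. Therefore $\av{\1_{\Omega_2}(\tq)\mathsf r^2}\les T^{-2B_1}$.

In an eigenbasis of $a(q)$, with eigenvalues $a_1,a_2\in[1,T^C]$,
\[
-\det\sM=\frac{a_2}{a_1}\sM_{22}^2+\sM_{12}^2+O(\mathsf r|\sM|)\ge T^{-C}|\sM|^2-T^C\mathsf r^2.
\]
Since $\det(1+D_pZ)\sim1$, it follows that $-\det D\tq\ge T^{-C}|D\tq|^2-T^C\mathsf r^2$ on $\{\tq\in\Omega_2\}$. On the other hand,
\[
\fint\chi_1(\tq)\det D\tq=0,
\]
because the integrand is the pull-back of an exact form. This proves the bound on $D\tq$ for large $B_1$. The bound on $Dq$ follows, since $|\partial_xZ|\le1$ outside $\mathcal B$.
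\end{proof}

Let $\nu=T^{-B_1/4}$. Although $\tq$ depends on the noise, it varies slowly enough for stationary fields to average against it.

\begin{lemma}\label{lem:average}
Let $\Theta(x,p)$ be stationary and centered. Assume that $D_p^j\Theta$ has variance and spectral density at most $T^C$ for $j\le3$ and $p\in\Omega_2$. Then $\av{\chi_0(\tq)\Theta(x,\tq)}$ is negligible.
\end{lemma}

\begin{proof}
Write $\chi_0\Theta=\Theta'+\nabla_x\cdot F$, where $\Theta'$ contains the modes $|k|\le\nu$. By Sobolev's inequality in $p$, we have $\av{\sup_p|\Theta'|^2}\le T^C\nu^2$ and $\av{\sup_p|D_pF|^2}\le T^C\nu^{-2}$. The chain rule gives $|\fint(\nabla_x\cdot F)(x,\tq)|\le\fint|D_pF(x,\tq)||D\tq|$. We conclude by Proposition \ref{prop:slow}(iii).
\end{proof}

\subsection{The second variation}\label{sec:second}

The second derivative of the minimum in \eqref{Phi} with respect to the noise, in the direction $e_k$, is
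\[
G(k)=\min\Big\{\fint a(q)^{-1}J\cdot\bar J\ :\ J\in X[e_k]+\cK+i\cK\Big\}.
\]
For $p\in\Omega_4$ we use the scalar product $(z,z')=a(p)z\cdot\bar z'$ and its norm $\|\cdot\|$. Let $w_k(p)=\|k\|^{-2}$ and
\[
\sC(k,k',k'')=\frac{D^3W(p)(k,k',k'')}{\|k\|\,\|k'\|\,\|k''\|},
\]
with $\sC=0$ if $k''=0$. Define
\[
\bar\Theta_k(p)=\frac{2\pi}{L^2}\sum_{|k'|>T^{-B_1}}\kappa_t(k')\,w_kw_{k'}\big(\sC(k,k',k+k')^2-\sC(k,k',k)^2\big).
\]
Since $|\sC|+|D\sC|_p\les U^{-1/2}$, we have
\begin{equation}\label{Thetabound}
|\bar\Theta_k|+|D\bar\Theta_k|_p\les w_k\tau^{-1}\log T.
\end{equation}

\begin{proposition}\label{prop:green}
For $1\le|k|\le e$,
\[
\EE\, G(k)=\av{\1_{\Omega_0}(q)\Big(w_k(q)\big(1+O(\plog\,\tau^{-3/2})\big)+\bar\Theta_k(q)\Big)}+O(T^{-B/4}).
\]
\end{proposition}

\begin{proof}
If $J$ is admissible and $\psi$ is periodic, then $\fint J\cdot\nabla\bar\psi=\fint e_k\bar\psi$ does not depend on $J$. Completing the square, we obtain
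\begin{equation}\label{gapG}
0\le\fint a(q)^{-1}J\cdot\bar J-G(k)\le\fint\big|a(q)^{-1/2}(J-a(q)\nabla\psi)\big|^2.
\end{equation}

{\it Step 1.} We construct competitors. Freeze $p$, write $a=a(p)$, and let
\[
\sg_0=\nabla(w_ke_k),\qquad \ff=a^{-1}(D^3W(p)X_p)\,\sg_0,\qquad \sg=\sg_0-\sP\ff,\qquad J_p=a(\sg+\ff).
\]
Then $\sg$ is a gradient, $-\nabla\cdot J_p=e_k$, and $\|\sg_0\|^2=w_k$. The fields $\bar e_k\ff$ and $\bar e_k\sP\ff$ are stationary and Gaussian. As in Lemma \ref{lem:cell}, outside a bad set we have $\|\ff\|+\|\sP\ff\|\le\plog\,(w_k/\tau)^{1/2}$ for all $p\in\Omega_3$.

Remove from $\ff$ its modes of frequency at most $\nu$. This changes $\sg$ and $J_p$ by a negligible amount in every moment, uniformly in $p$. The modified fields have the form $\nabla_x\psi(x,p)$ and $X[e_k]+\nabla_x^\perp\sigma(x,p)$, where $\bar e_k\psi$ and $\bar e_k\sigma$ are $\cO(T^C/\nu)$. As in Proposition \ref{prop:slow}, choose a Lipschitz cut-off $\vartheta'(x)$ which equals $1$ outside a bad set, and on whose support $\psi,\sigma,D_p\psi,D_p\sigma$ are at most $T^C/\nu$. We use in \eqref{gapG}
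\[
\tilde\psi=\vartheta'\chi_0(\tq)\psi(x,\tq),\qquad \tilde J=X[e_k]+\nabla^\perp\big(\vartheta'\chi_0(\tq)\sigma(x,\tq)\big).
\]
To make $\tilde J$ admissible we delete its modes of frequency at most $N_0$, whose norm is at most $N_0T^C/\nu$. This is negligible. So are the terms containing $D\tq$, by Proposition \ref{prop:slow}(iii), and the contributions of the bad sets. Up to negligible errors in mean square we thus have, with $p=\tq$,
\[
\nabla\tilde\psi=\chi_0\,\sg,\qquad \tilde J=\chi_0J_p+(1-\chi_0)X[e_k].
\]
By \eqref{abounds}, the region $\{\tq\notin\Omega_0\}$ contributes $O(T^{-B/4})$ to both integrals in \eqref{gapG}.

\medskip
{\it Step 2.} We expand on $\{\tq\in\Omega_0\}$, outside the bad sets. By Lemma \ref{lem:cell} and Proposition \ref{prop:slow}(ii), $a(q)=a+\tilde a$, where $\tilde a$ differs from $D^3W(p)X_p$ by at most $\plog\,\tau^{-1}a$ as a quadratic form. Hence the integrand on the right of \eqref{gapG} is at most $\plog\,w_k\tau^{-2}$. Let $\sP^k$ be the orthogonal projection onto $k$ for $(\cdot,\cdot)$. Up to errors $O(\plog\,w_k\tau^{-3/2})$,
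\begin{align*}
a(q)^{-1}J_p\cdot\bar J_p&=2\Re J_p\cdot\bar\sg-a(q)\sg\cdot\bar\sg
=w_k-\tilde a\sg_0\cdot\bar\sg_0+2\Re(\ff-\sP\ff,\sg_0)+\|\sP\ff\|^2,\\
w_k(q)&=w_k-\tilde a\sg_0\cdot\bar\sg_0+\|\sP^k\ff\|^2.
\end{align*}
Since $\sg_0$ is parallel to $k$, the difference of the two right-hand sides is $\Theta_k(x,\tq)$, where
\[
\Theta_k(x,p)=\Re\big((\sP-\sP^k)\ff,\ (\sP+\sP^k)\ff-2\sg_0\big).
\]

{\it Step 3.} We average. The field $\Theta_k$ is stationary. The mode $k'$ of the noise produces the mode $k+k'$ of $\ff$, on which $\sP$ acts as $\sP^{k+k'}$. Therefore
\[
\EE\,\Theta_k=\EE\|\sP\ff\|^2-\EE\|\sP^k\ff\|^2=\bar\Theta_k .
\]
The bound $|\sP^{k+k'}-\sP^k|\le T^C|k'|$ compensates the singularity of the symbol of $X_p$. So the first factor of $\Theta_k$, multiplied by $\bar e_k$, has spectral density at most $T^C$. The second factor has second moment at most $T^C$. By Wick's formula, $\Theta_k-\bar\Theta_k$ has variance and spectral density at most $T^C$, and the same applies to its derivatives in $p$. Lemma \ref{lem:average} allows us to replace $\Theta_k(x,\tq)$ by $\bar\Theta_k(\tq)$. By \eqref{Thetabound} and Proposition \ref{prop:slow}(i), we may then replace $\tq$ by $q$. Exchanging the cut-offs $\1_{\Omega_0}(\tq)$, $\chi_0(\tq)$ and $\1_{\Omega_0}(q)$ costs $O(T^{-B/4})$.
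\end{proof}

Let $\chi_*(k)=-|k|\chi'(|k|)$. This is a probability density with respect to $d\log|k|$.

\begin{lemma}\label{lem:integral}
With $I$ as in \eqref{defR},
\[
\iint\chi_*(k)\chi(|k'|)\,w_kw_{k'}\big(\sC(k,k',k+k')^2-\sC(k,k',k)^2\big)\frac{dk}{2\pi}\frac{dk'}{2\pi}=\frac{I[U]}{\det a}.
\]
\end{lemma}

\begin{proof}
Let $\theta$ and $\theta'$ be the angles of $a^{1/2}k$ and $a^{1/2}k'$ with the radial direction. Then $w_k\frac{dk}{2\pi}=(\det a)^{-1/2}\,d\log\|k\|\,\frac{d\theta}{2\pi}$ and
\[
\log\|k\|=\log|k|+f(\theta)+\text{const},\qquad f(\theta)=-\log|1-\lambda e^{2i\theta}|=\sum_{l\ge1}\frac{\lambda^l}{l}\cos2l\theta.
\]
With $z=\log(\|k'\|/\|k\|)$, write the two squares in the integrand as $S(\theta,\theta',z)$ and $S_0(\theta,\theta')=S(\theta,\theta',-\infty)$. Let $\Av$ denote the average over independent uniform $\theta,\theta'$ and independent $\sigma,\sigma'$ with density $\chi_*(e^\sigma)$. The integral equals $(\det a)^{-1}$ times
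\[
\Av\int_{-\infty}^{z_*}(S-S_0)\,dz,\qquad z_*=\sigma'-\sigma+f(\theta')-f(\theta).
\]
The symmetry $S(\theta,\theta',z)=S(\theta',\theta,-z)$ gives $\Av\int_0^{z_*}S\,dz=0$. We are left with
\begin{equation}\label{twoterms}
\int_{-\infty}^0\Av(S-S_0)\,dz+\Av\big[(f(\theta)-f(\theta'))S_0\big].
\end{equation}
Represent normalized directions by unit complex numbers $\omega_i$. By \eqref{cubic},
\[
\sC=\Re\big(\omega_1\omega_2\omega_3\,[c_3+c_1(\bar\omega_1^2+\bar\omega_2^2+\bar\omega_3^2)]\big).
\]
Averaging over simultaneous rotations turns $\sC^2$ into $\frac12c_3^2+\frac12c_1^2|\omega_1^2+\omega_2^2+\omega_3^2|^2$. For $\omega_1=1$ and $z<0$ we have $\omega_3^2=(1+e^z\omega_2)/(1+e^z\bar\omega_2)$, and the average of $|\omega_1^2+\omega_2^2+\omega_3^2|^2$ over $\omega_2$ is $5-2e^{2z}$. So the first term in \eqref{twoterms} is $-c_1^2/2$.

For the second term, $S_0=\frac12|Z|^2+\frac12\Re(e^{2i\theta'}Z^2)$ with $Z=c_3e^{2i\theta}+c_1e^{-2i\theta}+2c_1$. This gives
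\[
\Av f(\theta)S_0=(c_1^2+c_1c_3)\lambda+\tfrac14c_1c_3\lambda^2,\qquad \Av f(\theta')S_0=(c_1^2+\tfrac12c_1c_3)\lambda.
\]
Hence \eqref{twoterms} equals $I[U]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}

The regularized minimum is a smooth function of the finitely many modes of the noise, with bounded Hessian. The modes on which $v$ depends do not vary with $t$. Gaussian interpolation therefore gives
\[
-\partial_t\Phi=\frac12\,\frac{2\pi}{L^2}\sum_k\kappa(k)\chi_*(e^tk)\,\EE G(k).
\]
We rescale, insert Proposition \ref{prop:green}, and replace sums by integrals. The resulting error is negligible, since the lattice spacing is $\les T^{-B_2}$ and $B_2\gg B_1$. Let $\bar\kappa(t)=\int\kappa(k)\chi_*(e^tk)\,d\log|k|$. The angular mean of $|k|^2w_k$ is $(\det a)^{-1/2}$, so $w_k$ contributes $\frac12\bar\kappa(\det a)^{-1/2}$.

Call $t$ \emph{exceptional} if its distance to $\{t_1,t_0\}$ is at most $(C'+B_1+1)\log T$. For the other times we may replace $\kappa$ by $1$ in the term $\bar\Theta_k$. We may also include the frequencies $|k'|\le T^{-B_1}$, where the integrand is at most $T^C/|k'|$. Lemma \ref{lem:integral} then yields
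\[
\big|\partial_t\Phi+\bar\kappa\av{\1_{\Omega_0}(q)\cR[U](q)}\big|\le\bar\kappa\av{\1_{\Omega_0}(q)\,u\tau^{-7/4}}+CT^{-B/4}.
\]
For exceptional times, \eqref{Thetabound} gives the same estimate with $u\tau^{-7/4}$ replaced by $s^{-1/2}\cR[U]$. Furthermore, since $0\le\partial_sU\les u$,
\[
\partial_s\Phi=\av{\partial_sV(j)}=\av{\1_{\Omega_0}(q)\,\partial_sU(q)}+O(T^{-B/4}).
\]
Let $s^\pm(t)$ solve
\[
\frac{ds}{dt}=\bar\kappa\Big(1-\frac\gamma{2s}\pm s^{-1-\eta/3}\Big)\big(1\pm s^{-1/2}\1_{t\text{ exceptional}}\big),\qquad s(t_1)=s_1.
\]
By \eqref{super} and \eqref{sub}, $\pm\frac d{dt}\Phi^\pm(s^\pm(t),t)\ge-CT^{-B/4}$. Integrating, we obtain the two inequalities with $s_0^\pm=s^\pm(t_0)$. Finally,
\[
\frac d{dt}\Big(s+\frac\gamma2\log s\Big)=\bar\kappa+O\Big(s^{-1-\eta/3}\frac{ds}{dt}+s_1^{-1/2}\1_{t\text{ exceptional}}\Big),
\]
which integrates to \eqref{clock}.\qed

\section{Application to the optimal matching problem}\label{sec:appl}

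We fix $C_0=10/\beta$ and $B=100C_0$, and then large constants $B_1\ll B_2\ll B_3\ll B_4$. Let
\[
\ell_T=e^TT^{B_3},\qquad g_T=B_4\log T.
\]
Let $\cM_T$ be the set of multipliers of level $T$ which equal $1$ for $|k|>e^{-T+g_T}$. For large $T$, define $\cE(T)$ as the least $E\ge\log T$ such that, for all $L\ge e^{2T}$ and all $m\in\cM_T$,
\begin{align}
\EE\,\cP(m\zeta;v,\ell_T)&\le V_{T+E}(v)&&\text{for }v\in\R^2,\ |v|\le T^{C_0},\label{HU}\\
\EE\,\cD(m\zeta;p,\ell_T)&\ge\underline U_{T,E}(p)&&\text{for }p\in\DD,\label{HL}
\end{align}
where
\[
\underline U_{T,E}:=\frac u{\sqrt T}\Big(T-E\big(1+T^{-\eta}u^{-\beta(1+\eta)}\big)\Big)_+ .
\]
Taking $\Psi=0$ and $\psi=0$, we see from \eqref{X32} and \eqref{Vs} that
\begin{equation}\label{trivial}
\cE(T)\le T^{2C_0-4}.
\end{equation}
We shall improve this to a logarithmic bound.

\begin{proposition}\label{prop:E}
For large $T$ we have $\cE(T)\les\log T$.
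\end{proposition}

\subsection{Gluing across a spectral gap}

In this subsection $\log^KT\le t\le2\log^KT$ and $L\ge e^T$. We let $\zeta'$ be a copy of $\zeta$ which is independent of the Gaussian noise. We denote by $\EE'$ the conditional expectation given the Gaussian noise.

\begin{lemma}\label{lem:up}
Let $s=t+\cE(t)+1$, $t_1\ge t+g_t$, and $f=m\zeta'$ with $m\in\cM_t$. In the setting of Theorem \ref{thm:flow}, case (P), let $j$ be the regularized minimizer for $V_s$ and $\xi_{t_1}$. Then there is $\Psi$ with $\av{|\Psi|}\le e^{2t}$ and
\[
\av{|j+X[f]+\nabla^\perp\Psi|}\le\av{V_s(j)}+T^{-B/10}.
\]
\end{lemma}

\begin{proof}
Let $\tq$ be given by Proposition \ref{prop:slow}; in the present units its gradient bounds carry a factor $e^{-t_1}$. Where $\tq\in\Omega_3$, put $\tj=-\nabla U(\tq)$ and $\rho=|\tj|+\sqrt s$. By Proposition \ref{prop:slow}(i) and \eqref{Vs}, the components of $j-\tj$ along and across $\tj$ satisfy, as $T\to\infty$,
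\begin{equation}\label{jclose}
(j-\tj)_{\rm rad}=o(\rho),\qquad (j-\tj)_{\rm tan}=o(\rho\sqrt\delta).
\end{equation}
Note that $\sqrt s\ll t^{C_0}$ by \eqref{trivial}.

We take $\Psi=\sum_i\omega_i\Psi_i$. Here $(\omega_i)$ is a partition of unity depending only on the Gaussian noise, and the $\Psi_i$ are jointly stationary with $\zeta'$ and independent of that noise. Then
\begin{equation}\label{mix}
\EE'|j+X[f]+\nabla^\perp\Psi|\le\sum_i\omega_i\,\EE'|j+X[f]+\nabla^\perp\Psi_i|+\sum_i|\nabla\omega_i|\,\EE|\Psi_i|.
\end{equation}
We first split into three regimes, using cut-off functions of $\tq$ with derivatives at most $T^C$.

\medskip
{\it Moderate fluxes: $|\tj|\le t^{C_0}/4$.} Here $\tq\in\Omega_0$, $|j|\le t^{C_0}/2$ and $a(q)\les t^{5C_0}$. We subdivide by a partition of unity in the variable $j$, with mesh $d=t^{-3C_0}$ and nodes $v_i$. We take $\Psi_i$ from \eqref{HU} at level $t$ for $v_i$. Then
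\[
\EE'|j+X[f]+\nabla^\perp\Psi_i|\le V_{s-1}(j)+Cd,\qquad \EE|\Psi_i|\les t^{C_0}\ell_t .
\]
By Proposition \ref{prop:slow}(iii), the last sum in \eqref{mix} contributes at most $Cd^{-1}t^{6C_0}\ell_te^{-t_1}\le d$ times the cut-off of this regime, up to a term of negligible mean. Here we used $B_4\gg B_3$. By \eqref{Vs}, $V_{s-1}(j)+Cd\le V_s(j)$.

\medskip
{\it Large fluxes: $|\tj|\ge t^{C_0}/8$ and $\tq\in\Omega_1$.} We subdivide by a partition of unity in the variable $\tj/2$, with mesh $T^{-B}$ and nodes $v_i$. We take $\Psi_i$ from Lemma \ref{lem:crude} for $v_i$. The weights depend only on $\tq$, so their contribution to the last sum in \eqref{mix} has negligible mean. By \eqref{jclose},
\begin{align*}
\EE'|j+X[f]+\nabla^\perp\Psi_i|&\le|j-\tj/2|+|\tj/2|+C\rho^{-3+3\beta/2}+CT^{-B}\\
&\le|j|+o(\rho\delta)+C\rho^{-3+3\beta/2}+CT^{-B}.
\end{align*}
This is at most $V_s(j)+CT^{-B}$, since $V_s(j)-|j|\sim\rho\delta\ges\rho^{-3+2\beta}$ by \eqref{Vs}.

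\medskip
{\it Extreme fluxes: $\tq\notin\Omega_0$.} Here $|j|\ges T^{B/4}$ and we take $\Psi_i=0$. Since $X[f]$ is centered, \eqref{X32} gives
\[
\EE'|j+X[f]|\le|j|+C|j|^{-1/2}t^{3/4}\le V_s(j)+T^{-B/9}.
\]
Summing the three contributions proves the estimate. In all regimes $\EE|\Psi_i|\le e^tT^C\le e^{2t}$.
\end{proof}

For the lower bound, let $t_1=t+g_t$, and let $\xi$ be a Gaussian noise whose density $\kappa^+$ is supported in $\{|k|\le e^{-t_1}\}$. Let $\varphi$ be the Gaussian kernel of width $e^{t_1}$, so that $\varphi*\xi$ has density $\kappa^-=\hat\varphi^2\kappa^+$. Put
\[
E=\min(\cE(t),t),\qquad s^+=\max(t+E,E^{4/\eta}).
\]
Let $\Phi^+$ be the expectation of \eqref{dual} for $U^+=U^+_{s^+,E}$ and $\xi$. Let $\Phi^-$ be its expectation for $U^-=U^-_t$ and $\varphi*\xi$, and let $\phi^*$ be the corresponding maximizer of mean zero.

\begin{lemma}\label{lem:low}
Let $\phi=\varphi*\phi^*$ and $f=\1_{|k|>e^{-t}}\zeta'$. There is $\psi$ with $|\psi|\le2\ell_t$ and $|p_0+\nabla(\phi+\psi)|\le1$ such that
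\[
\av{(\phi+\psi)(\xi+f)}\ge(1+C)\Phi^--C\Phi^+.
\]
\end{lemma}

\begin{proof}
{\it Step 1.} The field $q=p_0+\nabla\phi$ satisfies $|q|\le1$ and $|Dq|\les e^{-t_1}$. Take a partition of unity $(\omega_i)$ of $\R^2$ with mesh $d=t^{-2C_0}$ and nodes $p_i$. Keep only the nodes with $\underline U_{t,E}(p_i)>0$; they satisfy $u(p_i)\ge t^{-1/\beta}$ and hence $\delta(p_i)\ge t^{-C_0/2}$. Let $\psi_i$ be stationary maximizers in \eqref{HL} at level $t$ for $p_i$, and set
\[
\psi=(1-t^{-1})\sum_i\omega_i(q)(\psi_i-\EE\psi_i).
\]
On the support of this sum, convexity gives
\[
|q+\nabla\psi|\le1-\delta(q)/t+Cd+Cd^{-1}\ell_te^{-t_1}\le1.
\]
Moreover $u(p_i)=u(q)(1+O(t^{-2}))$ if $\omega_i(q)\neq0$. By independence, $\av{\psi\xi}=\av{\phi f}=0$ and
\[
\av{\psi f}\ge(1-t^{-1})\sum_i\av{\omega_i(q)}\underline U_{t,E}(p_i)\ge\av{\underline U_{t,3E}(q)}.
\]

{\it Step 2.} We claim that
\begin{equation}\label{sandwich}
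U^--\underline U_{t,3E}\le C(U^+-U^-).
\end{equation}
The formula for $U^+_{s,E}$ is increasing in $s$, so we may check this with $s^+$ replaced by $t+E$. Let $\Lambda=u^{-\beta}$ and $D=E\big(1+\Lambda(\frac\Lambda{t+\Lambda})^\eta\big)$. Since $\log t\le E\le t$, the definitions give $\tau^+-\tau^-\ges D$. Hence
\[
U^+-U^-\ges u\min(D,\tau^-)/\sqrt{\tau^-}.
\]
If $D\ges\tau^-$, and in particular if $\Lambda\ge t$, this is $\ges U^-$ and \eqref{sandwich} follows. If $\Lambda\le t$, then $\tau^-\sim t$ and $|h|\les\log t\le E$. So $U^--\underline U_{t,3E}\les uD/\sqrt t$, and \eqref{sandwich} follows again.

\medskip
{\it Step 3.} By Jensen's inequality, $\av{\phi\xi+U^-(q)}\ge\Phi^-$. By definition, $\av{\phi\xi+U^+(q)}\le\Phi^+$. Together with Step 1 and \eqref{sandwich}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:E}}\label{sec:boot}

Let $t=2\log^KT$, $g=g_t$ and $\bar E=\sup\{\cE(t'):t/2\le t'\le t\}$. It suffices to show that
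\begin{equation}\label{rec}
\cE(T)\les E':=\log T+\bar E^{4/\eta}.
\end{equation}
Indeed, \eqref{trivial} and \eqref{rec} bound $\cE(T)$ by a power of $\log T$. Then $\bar E$ is bounded by a power of $\log\log T$, and \eqref{rec} gives the proposition.

Let $m\in\cM_T$ and $L\ge e^{2T}$. We shall apply Theorem \ref{thm:flow} with $t_0=T+1$, so that $\xi_{t_0}=0$. Note that the error in Lemma \ref{lem:couple} is now smaller than any power of $T$.

\medskip
{\it Step 1.} [The upper bound] Let $\mathcal I=\{e^{-t-g}<|k|\le e^{-t}\}$ and $\mathcal I'=\{e^{-t}<|k|\le e^{-t+g}\}$. The multiplier $m$ is the average of
\[
m+\1_{\mathcal I}-\1_{\mathcal I'}\qquad\text{and}\qquad m-\1_{\mathcal I}+\1_{\mathcal I'}.
\]
By convexity, it is enough to bound $\EE\cP$ for each of these. Put $t'=t-g$ for the first and $t'=t$ for the second, and let $t_1=t'+g$. In both cases the multiplier vanishes for $e^{-t_1}<|k|\le e^{-t'}$, and its restriction $m'$ to $|k|>e^{-t'}$ belongs to $\cM_{t'}$.

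By Lemma \ref{lem:couple} and the monotonicity noted in Section \ref{sec:loc}, we may replace the noise by $\xi+m'\zeta'$. Here $\xi$ is Gaussian with density $\kappa$, where $\kappa=4$ for $|k|$ in $(e^{-T},e^{-T+g_T}]$ and in $(e^{-t_1-g},e^{-t_1}]$, $\kappa=1$ in between, and $\kappa=0$ elsewhere.

Consider case (P) with $N_0=e^{-t_0}T^{-B_2}$, $M=1$ and $s_1=t'+\cE(t')+1$. The minimizer is $j=v+X[\xi]+\nabla^\perp\Psi_0$, and \eqref{bern} gives $\av{|\Psi_0|}\les T^{C_0}/N_0\le T^{-B}\ell_T$. We test $\cP$ with $\Psi_0+\Psi$, where $\Psi$ comes from Lemma \ref{lem:up} at level $t'$. By Theorem \ref{thm:flow},
\[
\EE\,\cP\le\Phi^+(s_1,t_1)+CT^{-B/10}\le V_{s_0}(v)+CT^{-B/10},\qquad s_0=T+O(\bar E+\log T).
\]
By \eqref{Vs}, the right-hand side is at most $V_{s_0+1}(v)$ for $|v|\le T^{C_0}$. This proves \eqref{HU} with $E\les E'$.

\medskip
{\it Step 2.} [The lower bound] We may assume that $u(p_0)^{-\beta}\le T$, since otherwise \eqref{HL} is trivial at $p_0$. As before, we may replace $m\zeta$ by $\xi+f$ as in Lemma \ref{lem:low}, with $\kappa^+$ the indicator function of $\{e^{-T+g_T}<|k|\le e^{-t-g}\}$. Theorem \ref{thm:flow} in case (D) applies to both $\kappa^\pm$. It bounds $\Phi^+$ from above and $\Phi^-$ from below by $U^\pm(p_0)\pm T^{-B/5}$, where now $s=T+O(E')$. Since $|\sqrt\tau-\sqrt T|\le|\tau-T|/\sqrt T$, Lemma \ref{lem:low} yields
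\begin{equation}\label{lowval}
\av{(\phi+\psi)(\xi+f)}\ge\frac{u}{\sqrt T}\Big(T-CE'\big(1+T^{-\eta}u^{-\beta(1+\eta)}\big)\Big),\qquad u=u(p_0).
\end{equation}

It remains to enforce the constraint $|\phi+\psi|\le\ell_T$. Since $-D^2U^-\ge1$, the map $X[\xi]\mapsto\nabla\phi$ is $1$-Lipschitz in $L^2$. The Fourier coefficients of $\nabla\phi$ are centered by stationarity, and $\xi$ has no frequencies below $e^{-T}$. So the Gaussian Poincar\'e inequality gives $\EE|\widehat{\nabla\phi}(k)|^2\les e^{2T}L^{-2}$. Split $\phi=\phi_1+\phi_2$ into low and high modes at the frequency $e^{-T}T^{-B_3/2}$. Then
\[
\av{|\nabla\phi_1|^2}\les T^{-B_3},\qquad \av{|\phi_2+\psi|^2}\les\ell_T^2\,T^{-B_3}.
\]
Tile $\T_L$ by squares $Q$ whose side lies between $\ell_T/2$ and $\ell_T$. On each $Q$, subtract from $\phi+\psi$ its mean and truncate the result at $\pm\delta(p_0)\operatorname{dist}(\cdot,\partial Q)$. The new function is admissible for $\cD$. By the inequalities of Poincar\'e and Chebyshev, and since $B_3\gg B$, the gradient has changed only on a set of mean volume fraction $\les T^{-B}$. By \eqref{X32} and its Gaussian analogue, the left-hand side of \eqref{lowval} changes by $O(T^{1/2-B/3})$. This proves \eqref{HL} with $E\les E'$, and hence \eqref{rec}.\qed

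\subsection{Proof of Theorem \ref{thm:main}}

The bounds on $\gamma$ are contained in Lemma \ref{lem:gamma}. Let $L=\sqrt n$, $T=\log L$ and $t=2\log^KT$. Let $\mathcal W(f)$ be the supremum of $\fint\phi f$ over all $1$-Lipschitz functions on the square $[0,L]^2$. Let $\mathcal W_{\rm per}(f)\le\mathcal W(f)$ be the supremum over periodic ones. We show that
\begin{equation}\label{goal}
\EE\,\mathcal W_{\rm per}(\zeta),\ \EE\,\mathcal W(\zeta)=u(0)\sqrt{T-\tfrac\gamma2\log T}+O\Big(\frac{\log t}{\sqrt T}\Big).
\end{equation}

Define $t_0$ by $e^{-t_0}=T^{B_2+8}/L$. In each application of Theorem \ref{thm:flow} below we have $s_1=t+O(\log t)$, by Proposition \ref{prop:E}, and $\int_{t_1}^{t_0}\kappa=t_0-t+O(\log t)$. Thus
\[
s_0=t_0-\tfrac\gamma2\log T+O(\log t),\qquad \sigma^2:=\av{|X[\xi_{t_0}]|^2}=T-t_0+O(1).
\]
Since $\sigma^2\les\log T$, the right-hand side of \eqref{goal} equals
\begin{equation}\label{target}
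u(0)\Big(\sqrt{s_0}+\frac{\sigma^2}{2\sqrt{s_0}}\Big)+O\Big(\frac{\log t}{\sqrt T}\Big).
\end{equation}

{\it Step 1.} [The lower bound on the torus] We use Lemmas \ref{lem:couple} and \ref{lem:low} with $p_0=0$ and $\kappa^+=\1_{|k|\le e^{-t-g_t}}$, followed by Theorem \ref{thm:flow}. This gives
\[
\EE\,\mathcal W_{\rm per}(\zeta)\ge(1+C)\Phi^-(s_0^-,t_0)-C\Phi^+(s_0^+,t_0)-T^{-1}.
\]
Testing \eqref{Phi} with $j=X[\xi_{t_0}]$ and using \eqref{Vquad}, we see that $\Phi^+(s_0^+,t_0)$ is at most \eqref{target}.

The field $X[\xi_{t_0}]$ is a Gaussian trigonometric polynomial whose degree is a power of $T$ and whose variance is $O(\log T)$. So $\sup|X[\xi_{t_0}]|\le T^{1/4}$ outside an event of negligible probability. When this holds we test \eqref{dual} with $\nabla\phi=u(0)s_0^{-1/2}X[\xi_{t_0}]$, and otherwise with $\phi=0$. By \eqref{reg} and the expansion $u(p)=u(0)-|p|^2/(2u(0))+O(|p|^4)$, the value $\Phi^-(s_0^-,t_0)$ is at least \eqref{target}. This proves the lower bound in \eqref{goal}.

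\medskip
{\it Step 2.} [The upper bound on the square] Let $H[f]$ be the gradient of a harmonic function on the square such that $X[f]+H[f]$ has zero normal component on the boundary. Its periodic extension is divergence-free. The trace theorem gives
\[
\fint|H[e_k]|^2\les|k|^{-2}\sum_{i=1,2}(1+L|k_i|)^{-1/2}.
\]
Summing over $k$, we obtain $\av{|H[\1_{|k|>N}\zeta]|^2}\les(1+LN)^{-1/2}$ for $N\ge0$, and likewise for Gaussian noise.

Let $\omega$ be a cut-off function which vanishes on the boundary of the square, equals $1$ at distance at least $\ell=LT^{-6}$ from it, and satisfies $|\nabla\omega|\le1/\ell$. With $J=X[\zeta]+H[\zeta]$, we have for every periodic $\Psi$
\[
\mathcal W(\zeta)\le\fint|J+\nabla^\perp(\omega\Psi)|\le\fint|J+\nabla^\perp\Psi|+\frac{|\Psi|}\ell+(1-\omega)|J|.
\]
By \eqref{X32}, the last term has mean $O(T^{-3/2})$. With $N_0=T^8/L$ and $v=H[\1_{|k|\le N_0}\zeta]$, we deduce
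\[
\EE\,\mathcal W(\zeta)\le\EE\,\cP(\zeta;v,\ell)+T^{-1}.
\]

We now repeat Step 1 of Section \ref{sec:boot} with $m=1$ on all nonzero modes, with the present $N_0$ and $t_0$, and with $\kappa=1$ for all $|k|\le e^{-t_1-g}$. The field $v$ involves only $O(T^{16})$ modes. By the estimate on Fourier coefficients in the proof of Lemma \ref{lem:couple}, it may be replaced by $H[\1_{|k|\le N_0}\xi]$ at negligible cost. We are then in case (P). By \eqref{bern}, the penalty term satisfies $\ell^{-1}\av{|\Psi_0+\Psi|}\les\sqrt T/(\ell N_0)=T^{-3/2}$. For each of the two multipliers we obtain
\[
\EE\,\cP\le\Phi^+(s_0,t_0)+T^{-1}\le\av{V_{s_0}(v+X[\xi_{t_0}])}+T^{-1}.
\]
The fields $v$ and $X[\xi_{t_0}]$ are orthogonal in $L^2$, and $\av{|v|^2}\les1$. By \eqref{Vquad}, the right-hand side is therefore at most \eqref{target}. This completes the proof of \eqref{goal}.

\medskip
{\it Step 3.} [Conclusion] A Poisson sample of size $N$ and a sample of size $n$ can be coupled so that they differ by $|N-n|$ independent uniform points. By the upper bound of \cite{AKT}, applied to these points, the expectations in \eqref{goal} change by $O(n^{-1/4}\sqrt{\log n})$ if we use samples of size $n$. For such samples, scaling and Kantorovich--Rubinstein duality give
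\[
W_1(\mu_n,dx)=\frac{\mathcal W(\zeta)}{\sqrt{2\pi n}}\qquad\text{and}\qquad W_1(\mu_n,\mu_n')=\frac{\mathcal W(\zeta)}{\sqrt{\pi n}}
\]
for the two choices of $\zeta$, and the same holds on the torus with $\mathcal W_{\rm per}$. Since $T=\frac12\log n$ and $\log t\les\log\log\log n$, the theorem follows from \eqref{goal}.\qed

\end{document}
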